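\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ppi}{\boldsymbol\pi}
\newcommand{\uk}{{\underline k}}
\newcommand{\um}{{\underline m}}
\newcommand{\PGL}{\mathrm{PGL}}
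\newcommand{\M}{\mathrm M}
\newcommand{\ES}{\mathrm{ES}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Sha}{\mathrm{Sha}_{\mathrm{an}}}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\title[Factorization of periods of quaternionic modular forms]{Factorization of periods of quaternionic modular forms and the conjectures of Oda and of Prasanna--Venkatesh}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ be a cohomological cuspidal representation of $\PGL_2$ over a number field. We show that the lowest and highest degree periods of all its Jacquet--Langlands transfers factor into invariants indexed by places. The factorization holds modulo the coefficient field of $\Pi$, with no square root ambiguity and no hypothesis on the base field, the weight or the level. The invariants at real places are unchanged by quadratic base change. For elliptic curves, we deduce Oda's conjecture in general from the Birch and Swinnerton-Dyer formula in rank zero. We prove it unconditionally for curves parametrized by Shimura curves, and for their base changes along towers of quadratic extensions of any signature.
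\end{abstract}

\maketitle

\section{Introduction}

A cohomological modular form has many periods: one for each quaternion algebra to which it transfers and each choice of signs at infinity. Conjectures of Shimura and Oda predict that they are all monomials in a few invariants, which for an elliptic curve come from its period lattices. Guitart and Molina \cite{GM} related these periods to special values of $L$-functions over an arbitrary number field. For elliptic curves whose conductor is not a square, they deduced the predicted relations up to the square root of a rational number, assuming in general a weak form of the Birch and Swinnerton-Dyer conjecture. Here we prove the exact relations among the automorphic periods, unconditionally and in all weights and levels, and we apply them to the conjectures of Oda and of Prasanna--Venkatesh.

\subsection{Statement of the main results}

Let $F$ be a number field of degree $d$ with $r_1$ real and $r_2$ complex places. Let $\Pi$ be a cohomological cuspidal representation of $\PGL_2(\A_F)$ of conductor $N$, weight $\uk=(k_\nu)_{\nu:F\hookrightarrow\C}$ (so the $k_\nu\geq2$ are even) and coefficient field $L_\Pi\subset\C$. Write $\cD$ for the finite set of places where $\Pi$ is square-integrable; it contains the real places. Then $\Pi$ transfers to a representation $\pi$ of $G=B^\times/F^\times$ exactly when the quaternion algebra $B$ satisfies $\Ram(B)\subseteq\cD$.

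Let $\Sigma_B$ be the set of archimedean places split in $B$, let $\Sigma_B^\R$ be the real ones, and put $r_1^B=r_1-\#\Sigma_B^\R$. Each $\varepsilon_\R\in\{\pm1\}^{\Sigma_B^\R}$ gives a sign vector $(\varepsilon_\R,\underline1)$ of \emph{lowest degree} and a sign vector $(\varepsilon_\R,-\underline1)$ of \emph{highest degree}, the second entry referring to the complex places. For such a vector $\varepsilon$, the period $\Omega^\pi_\varepsilon\in\C^\times/L_\Pi^\times$ of \cite{GM} compares the Eichler--Shimura class of a normalized form with a rational class. In \S\ref{sec:periods} we recall the definition, and extend it to algebras ramified at primes whose square divides $N$. In this introduction $\equiv$ denotes equality in $\C^\times/L_\Pi^\times$. We write $\ppi=3.14\ldots$ and $|\uk|=\sum_\nu k_\nu$.

\begin{theorem}[\S\ref{sec:factorization}]\label{thm:main}
There are non-zero complex numbers $\Omega_0$, $R$, $t_\sigma$ (for $\sigma$ real) and $u_v$ (for $v\in\cD$) such that, for every $B$ with $\Ram(B)\subseteq\cD$ and every $\varepsilon_\R\in\{\pm1\}^{\Sigma_B^\R}$,
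\begin{equation}\label{eq:main}
\Omega^\pi_{(\varepsilon_\R,\underline1)}\equiv\Omega_0\prod_{\varepsilon_{\R,\sigma}=-1}t_\sigma^{-1}\prod_{v\in\Ram(B)}u_v,
\qquad\qquad
\frac{\Omega^\pi_{(\varepsilon_\R,\underline1)}}{\Omega^\pi_{(\varepsilon_\R,-\underline1)}}\equiv R.
\end{equation}
They satisfy $u_v^2\equiv1$ for $v$ finite, $u_\sigma^2\equiv(\ppi i\,t_\sigma)^{-1}$ for $\sigma$ real, and
\begin{equation}\label{eq:R}
R\equiv\frac{\ppi^{|\uk|+r_2}(\ppi i)^{r_1}\,\Omega_0^2}{L(1,\Pi,\ad)}\prod_{\sigma\ \mathrm{real}}t_\sigma^{-1}.
\end{equation}
\end{theorem}

In particular, let $\sigma\in\Sigma_B^\R$, and let $(\varepsilon,\pm)$ be two sign vectors of lowest or highest degree that differ only at $\sigma$. Then
\begin{equation}\label{eq:ratio}
\Omega^\pi_{(\varepsilon,+)}/\Omega^\pi_{(\varepsilon,-)}\equiv t_\sigma,
\end{equation}
independently of $B$, of $\varepsilon$ and of the degree.

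For totally real $F$, factorizations of this kind were conjectured by Shimura \cite{Sh83,Sh88}. Up to algebraic numbers, and under some restrictions, they were proved by Harris \cite{Ha} for Petersson norms and by Yoshida \cite{Yo94,Yo95} for the periods themselves. Ichino and Prasanna \cite{IP} compare the rational Hodge structures attached to two algebras with the same $\Sigma_B$. Exact relations in weight two were stated by Oda \cite{Od} under hypotheses on the class number and on twists, but the proofs appear to be incomplete \cite[Remark 1.15]{GM}. According to \cite[Remark 1.16]{GM}, Hida expects to refine Yoshida's theorem to the field of rationality; we have not seen that work.

The closest results to ours are \cite[Propositions 1.11 and 1.13]{GM}. They give \eqref{eq:ratio} modulo $(\Q^\times)^{1/2}$ and in lowest degree, for elliptic curves of non-square conductor, assuming either a conjecture on central values or the existence of a Shimura curve.

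The second result compares different base fields.

\begin{theorem}[\S\ref{sec:basechange}]\label{thm:bc}
Let $F'/F$ be a quadratic extension, and let $\sigma'$ be a real place of $F'$ above $\sigma$. Then $t_{\sigma'}(\Pi_{F'})\equiv t_\sigma(\Pi)$.
\end{theorem}

Integral period relations for quadratic base change are studied in \cite{TU} over $\Q$ and in \cite{LX} for totally real extensions. Theorem \ref{thm:bc} is only a rational statement, but it isolates a single place and allows any signature.

The proofs keep track of central values modulo \emph{squares} in $L_\Pi^\times$. Waldspurger's formula computes the square of a period, and a number is known modulo $L_\Pi^\times$ once its square is known modulo $L_\Pi^{\times2}$. That normalized central values are squares goes back to Waldspurger \cite{Wa85}; for our periods and quadratic characters it is \cite[Proposition 1.2]{GM}. We extend this to certain characters of order four. These induce dihedral representations which, by a classical observation, are also induced from quadratic characters of another quadratic extension $K/F$. Changing one sign over $F$ changes two signs over $K$, so root numbers no longer obstruct non-vanishing. Waldspurger's formula over $K$ then gives an exchange relation among four periods, from which the factorization follows. The reduction of a factorization to exchange relations also appears in Lin's work \cite{Li}, and Artin formalism modulo squares is exploited on the arithmetic side in \cite{DD}.

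\subsection{The conjectures for elliptic curves}

In the rest of the introduction $\Pi$ is attached to an elliptic curve $A/F$, so that $L(s,A)=L(s-\frac12,\Pi)$ factor by factor, $\uk=(2,\dots,2)$ and $L_\Pi=\Q$. Fix an invariant differential $\omega_A$. For each archimedean place $\sigma$, choose a basis $\Omega_{\sigma,1},\Omega_{\sigma,2}$ of the $\Q$-span of its periods, with $\Omega_{\sigma,1}\in\R$ and $\Omega_{\sigma,2}\in i\R$ when $\sigma$ is real. Put
\[
\tau_\sigma=\Omega_{\sigma,1}/\Omega_{\sigma,2},\qquad
\Omega_A=\prod_{\sigma\ \mathrm{real}}\Omega_{\sigma,1}\prod_{\sigma\ \mathrm{complex}}\mathrm{Im}\bigl(\Omega_{\sigma,1}\overline{\Omega_{\sigma,2}}\bigr).
\]
We use Oda's conjecture in the form of \cite[Conjecture 1.5]{GM}; its extension to arbitrary signature comes from \cite{GMS}.

\begin{conjecture}[Oda]\label{conj:oda}
For every $B$ with $\Ram(B)\subseteq\cD$, every $\sigma\in\Sigma_B^\R$ and every $\varepsilon$ of lowest or highest degree, $\Omega^\pi_{(\varepsilon,+)}/\Omega^\pi_{(\varepsilon,-)}\equiv\tau_\sigma$.
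\end{conjecture}

By the conjecture of Prasanna--Venkatesh we mean the consequence of \cite{PV} formulated in \cite[Conjecture 1.6]{GM}. It expresses $\Omega^\pi_{(\varepsilon_\R,\underline1)}/\Omega^\pi_{(\varepsilon_\R,-\underline1)}$ through the Beilinson regulator of the adjoint motive of $A$. The predicted value does not depend on $B$ or $\varepsilon_\R$.

Finally, let $A'$ be an elliptic curve over a number field $K$ with $L(1,A')\neq0$, and let $\omega'$ be an invariant differential. Put $C_w=\int_{A'(K_w)}|\omega'|_w$ for archimedean $w$, using twice the Lebesgue measure on $\C$. For finite $w$ put $C_w=c_w|\omega'/\omega'_w|_w$, where $c_w$ is the Tamagawa number and $\omega'_w$ is a N\'eron differential. The analytic order of the Tate--Shafarevich group is
\[
\Sha(A')=L(1,A')\,|\mathrm{disc}\,K|^{1/2}\,\bigl(\#A'(K)_{\rm tors}\bigr)^2\Big/\prod_wC_w(A',\omega').
\]
The Birch and Swinnerton-Dyer conjecture, together with Cassels' theorem \cite{Cas}, implies that $\Sha(A')\in\Q^{\times2}$. The weaker assertion $\Sha(A')\in\Q^\times$ is \cite[Conjecture 1.7]{GM}.

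\subsection{Applications to Oda's conjecture}

By \eqref{eq:ratio}, Conjecture \ref{conj:oda} amounts to the $r_1$ congruences $t_\sigma\equiv\tau_\sigma$. Each of them can be tested on a single algebra and a single sign vector.

\begin{theorem}\label{thm:oda}
Conjecture \ref{conj:oda} holds for $A$ in each of the following cases.
\begin{enumerate}
\item[(a)] $A=A_0\times_{F_0}F$, where $F_0$ is totally real, $F/F_0$ is a (possibly trivial) tower of quadratic extensions, and $A_0$ is modular; moreover, either $[F_0:\Q]$ is odd or the representation attached to $A_0$ is square-integrable at some finite place.
\item[(b)] $\Sha(A')\in\Q^{\times2}$ whenever $K/F$ is quadratic and $A'$ is a quadratic twist of $A_K$ with $L(1,A')\neq0$.
\item[(c)] $N$ is not a square, and $\Sha(A')\in\Q^\times$ for all quadratic twists $A'$ of $A$ with $L(1,A')\ne0$.
\end{enumerate}
\end{theorem}

\begin{proof}
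In case (b), $t_\sigma\equiv\tau_\sigma$ follows from Proposition \ref{prop:bsd}. In case (c) it follows from \cite[Proposition 1.9]{GM}, which proves the conjecture for $B=\M_2(F)$ in lowest degree.

In case (a), Theorem \ref{thm:bc} reduces us to $F=F_0$. There is then an algebra $B$ with $\Ram(B)\subseteq\cD$ and $\Sigma_B=\{\sigma\}$, and we argue as in \cite[Proposition 1.13]{GM}. By \cite{Car,Fa}, $A$ is a quotient over $F$ of the Jacobian of a Shimura curve attached to $B$, and $H^1(A_\sigma(\C),\Q)$ pulls back into the $\pi$-part of its cohomology. Complex conjugation acts by $\pm1$ on the image of $\ES_\pm$ \cite{MS}, and the holomorphic classes are the sums $\ES_+(\phi)+\ES_-(\phi)$. Now $\omega_A=\Omega_{\sigma,1}e^++\Omega_{\sigma,2}e^-$ with $e^\pm$ rational classes of sign $\pm$. Hence there is $\phi\neq0$ such that $\ES_+(\phi)/\Omega_{\sigma,1}$ and $\ES_-(\phi)/\Omega_{\sigma,2}$ are both rational. This gives $t_\sigma\equiv\Omega^\pi_+/\Omega^\pi_-\equiv\tau_\sigma$.
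\end{proof}

Case (a) is unconditional and includes fields with complex places. For example, it applies to the base change to $\Q(\sqrt[4]2)$ of any elliptic curve over $\Q$. Case (c) has the hypotheses of \cite[Proposition 1.11]{GM}, but it gives the exact congruence. It also covers the highest degree, for which \cite[Proposition 1.12]{GM} assumes the conjecture of Prasanna--Venkatesh.

\subsection{Applications to the conjecture of Prasanna--Venkatesh}

The deduction of this conjecture from Beilinson's in \cite[Proposition 1.17]{GM} assumes Oda's conjecture in lowest degree and that $N$ is not a square. The first assumption can now be dropped, and under hypothesis (b) so can the second.

\begin{corollary}\label{cor:pv}
If the conjecture of Prasanna--Venkatesh holds for one pair $(B,\varepsilon_\R)$, then it holds for all. Under hypothesis \textup{(b)} or \textup{(c)} of Theorem \ref{thm:oda} we have
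\begin{equation}\label{eq:Rgeom}
R\equiv\frac{\ppi^{r_2}(\ppi i)^{r_1}}{L(1,\Pi,\ad)}\prod_{\sigma\ \mathrm{real}}\Omega_{\sigma,1}\Omega_{\sigma,2}\prod_{\sigma\ \mathrm{complex}}\mathrm{Im}\bigl(\Omega_{\sigma,1}\overline{\Omega_{\sigma,2}}\bigr)^2,
\end{equation}
and the conjecture then follows from Beilinson's conjecture for the adjoint motive \cite[Conjecture 1.8]{GM}.
\end{corollary}

\begin{proof}
The first claim is the second congruence of \eqref{eq:main}. We have $\Omega_0^2\equiv\ppi^{-2d}\Omega_A^2$, by Proposition \ref{prop:bsd} under (b) and by the proof of \cite[Proposition 1.9]{GM} under (c). Substituting this and $t_\sigma\equiv\tau_\sigma$ in \eqref{eq:R} gives \eqref{eq:Rgeom}. This is the last congruence in the proof of \cite[Proposition 1.17]{GM}, where it is matched with Beilinson's prediction.
\end{proof}

\begin{remark}
We do not prove Oda's conjecture in full. Outside case (a) the congruences $t_\sigma\equiv\tau_\sigma$ remain conditional. We also say nothing about the intermediate degrees, which occur when $r_2\geq2$. Finally, our congruences refer to the given embedding $L_\Pi\subset\C$, and we do not claim that they are equivariant under $\mathrm{Aut}(\C)$.
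\end{remark}

Section \ref{sec:prelim} fixes notation. Section \ref{sec:local} defines the local constants and compares them. Section \ref{sec:global} proves the formula modulo squares and the two main theorems. Appendix \ref{app:bsd} contains the computation with the Birch and Swinnerton-Dyer formula, and Appendix \ref{app:twists} the non-vanishing statement.

\section{Preliminaries}\label{sec:prelim}

From now on $\Pi$ has arbitrary weight. Let $L\subset\C$ be any number field containing $L_\Pi$, and let $S$ be any finite set of places containing the archimedean ones and those dividing $N$. For $x,y\in\C^\times$ we write $x\equiv y$ if $x/y\in L^\times$, and $x\sim y$ if $x/y\in L^{\times2}$. Thus
\begin{equation}\label{eq:square}
x\equiv y\quad\Longleftrightarrow\quad x^2\sim y^2 .
\end{equation}
The coefficient field of a base change of $\Pi$ is contained in $L_\Pi$, so the same $L$ serves for all of them.

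Quadratic characters are allowed to be trivial, and $\theta_a$ denotes the one attached to $F(\sqrt a)/F$. We write $\eta_{E/F}$ and $D_{E/F}$ for the character and the discriminant of a quadratic extension, $d_F$ for the different of $F$, $q_v$ for the residue cardinality at $v$, and $\|\cdot\|$ for the absolute norm of an ideal. Completed $L$-functions are denoted by $\Lambda$.

\subsection{Haar measures}\label{sec:measures}

We use the measures of \cite[\S2.1]{GM} and \cite{CST}. The group $G(\A_F)$ has its Tamagawa measure. For a torus $T=E^\times/F^\times$ and a finite place $v$, the image of $\cO_{E_v}^\times$ in $T_v=T(F_v)$ has volume $|D_{E/F}d_F|_v^{1/2}$. At infinity, $\C^\times/\R^\times$ has volume $2$, the group $\R^\times$ has the measure $dt/|t|$, and $\C^\times=\R_+\times S^1$ has the product of $dr/r$ with a measure of mass $4$.

\subsection{Finite dimensional representations}

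Put $m_\nu=(k_\nu-2)/2$. For $a\in F^\times$, the number $a^\um=\prod_\nu\nu(a)^{m_\nu}$ lies in $L^\times$. Let $B_0\subset B$ be the subspace of trace zero, and let $V_\nu$ be the harmonic part of $\mathrm{Sym}^{m_\nu}(B_0\otimes_\nu\C)$. Put $V_\sigma=\bigotimes_{\nu\mid\sigma}V_\nu$ and $V=\bigotimes_\sigma V_\sigma$. By Galois descent, the $G(F)$-module $V$ and its invariant pairing $(\ ,\ )$ have a model $V_L$ over $L$ \cite[\S2.4]{GM}.

For $h$ of trace zero, $[h]$ denotes the tensor product of the harmonic projections of the powers $h^{m_\nu}$, taken in $V$ or in $V_\sigma$. If $h\in B_0$, then $[h]$ is Galois invariant, so it lies in $V_L$.

\subsection{Root numbers and toric functionals}\label{sec:roots}

For a quadratic character $\theta$ of $F_v^\times$, put
\[
e_v(\theta)=\theta(-1)\,\epsilon(\tfrac12,\Pi_v\otimes\theta)\,\epsilon(\tfrac12,\Pi_v)\in\{\pm1\}.
\]
If $v\notin\cD$, then $\Pi_v$ is a principal series and $e_v$ is identically $1$. If $v\in\cD$, there is a quadratic character $\xi_v$ with $e_v(\xi_v)=-1$, and we fix one. At a real place it is the sign character. At a finite place its existence is part of Waldspurger's local theory \cite{Wa91}.

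Let $\pi_v$ be the transfer of $\Pi_v$ to $B_v$, and let $E_v\subset B_v$ be a quadratic \'etale algebra with character $\eta_v$. Let $\chi_v$ be a unitary character of $T_v$, and put $\varrho_v=\Ind\chi_v$. The space $\Hom_{T_v}(\pi_v\otimes\chi_v,\C)$ has dimension at most one. By Tunnell and Saito \cite{Tu,Sa}, it is non-zero exactly when the Hasse invariant of $B_v$ equals $\eta_v(-1)\epsilon(\frac12,\Pi_v\times\varrho_v)$. This sign is $1$ if $v\notin\cD$, and it is $e_v(\theta)e_v(\theta')$ if $\varrho_v=\theta\oplus\theta'$ with $\theta,\theta'$ quadratic. When the space is non-zero, so is the bilinear form
\[
I_v(\phi,\phi')=\frac{L(1,\eta_v)L(1,\Pi_v,\ad)}{\zeta_v(2)L(\frac12,\Pi_v\times\varrho_v)}\int_{T_v}\langle t\phi,\phi'\rangle_v\,\chi_v(t)\,dt,
\]
where $\langle\ ,\ \rangle_v$ is any non-zero invariant bilinear form on $\pi_v$ \cite{Wa85}.

\subsection{Normalized central values}

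Let $\varrho$ be a quadratic character, or an orthogonal Artin representation of dimension two, with conductor $\ff(\varrho)$ and determinant $\theta_\alpha$. If $\Lambda(\frac12,\Pi\times\varrho)\neq0$, we put
\[
\cL(\Pi,\varrho)=\Lambda(\tfrac12,\Pi\times\varrho)\,\|\ff(\varrho)\|^{1/2}\,\alpha^\um\ \in\ \C^\times/L^{\times2}.
\]
This class does not depend on the choice of $\alpha$, and $\cL(\Pi,\theta\oplus\theta')\sim\cL(\Pi,\theta)\cL(\Pi,\theta')$.

\begin{lemma}\label{lem:dihedral}
Let $K=F(\sqrt\Delta)$ be a quadratic extension with $\Pi_K$ cuspidal. Let $\theta$ be a quadratic Hecke character of $K$ that is not $\Gal(K/F)$-invariant. Then $\Ind_K^F\theta=\Ind_E^F\chi$ for a quadratic extension $E/F$ and a character $\chi$ trivial on $\A_F^\times$, with $\chi^2=\eta_{K/F}\circ\Nm_{E/F}$. If $\Lambda(\frac12,\Pi_K\otimes\theta)\ne0$, then
\[
\cL(\Pi,\Ind_K^F\theta)\sim\|D_{K/F}\|^{1/2}\Delta^\um\,\cL(\Pi_K,\theta).
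\]
\end{lemma}

\begin{proof}
The image of $\varrho=\Ind_K^F\theta$ is the group of signed permutation matrices, which is dihedral of order $8$. Let $E$ correspond to the subgroup of rotations, so that $\det\varrho=\eta_{E/F}$. Then $\varrho=\Ind_E^F\chi$ with $\chi$ of order $4$, and the identity $\det\varrho=\eta_{E/F}\cdot\chi|_{\A_F^\times}$ shows that $\chi|_{\A_F^\times}=1$. The rotations of order $4$ are the non-diagonal ones, so $\chi^2$ is the restriction of $\eta_{K/F}$.

If $\theta=\theta_a$, then $\det\varrho=\theta_{\Delta\Nm a}$ and $(\Delta\Nm a)^\um=\Delta^\um a^\um$, where $a^\um$ is formed with the weight of $\Pi_K$. The last claim follows from this, from $\ff(\varrho)=D_{K/F}\Nm\ff(\theta)$, and from the inductivity of $L$-functions.
\end{proof}

\section{Local representations and toric integrals}\label{sec:local}

In this section $B_v$ is $\M_2(F_v)$ or, when $v\in\cD$, the division algebra. All choices are local, and the same ones are used for every global algebra.

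\subsection{Rational structures and pairings}\label{sec:models}

Let $v$ be finite. By \cite[Th\'eor\`eme 3.13]{Cl} and strong multiplicity one, $\Pi_v$ is isomorphic to its conjugates under $\mathrm{Aut}(\C/L)$. If $B_v$ is split, the translates of a newvector $\phi_v^0$ therefore span an $L$-structure $\pi_{v,L}$. We normalize the pairing by $\langle\phi_v^0,\phi_v^0\rangle_v=1$.

If $B_v$ is a division algebra, then $\pi_v$ is finite dimensional and its character takes values in $L$. By \S\ref{sec:roots}, the torus attached to $\xi_v$ fixes exactly one line, so the Schur index over $L$ is one. We fix an $L$-structure $\pi_{v,L}$ and a non-zero invariant form that is $L$-valued on it. When $\dim\pi_v=1$ we ask that a generator have square $(q_v+1)/(q_v-1)$, to agree with \cite{GM}. Otherwise any choice will do; it affects only $u_v$.

Let $\sigma$ be archimedean. If $B_\sigma$ is split, \cite[\S3]{GM} constructs cocycles $c_\sigma^\pm$ for relative Lie algebra cohomology with values in $\Hom(V_\sigma,\pi_\sigma)$. They have degree one, except that $c_\sigma^-$ has degree two when $\sigma$ is complex. If $B_\sigma$ is ramified, then $\pi_\sigma=V_\sigma$ and the cocycle is the identity, in degree zero. We scale $\langle\ ,\ \rangle_\sigma$ so that it takes the value $1$ on the tensor $\delta s(\Upsilon_\sigma)$ of \cite[\S5.2]{GM}, formed with the trivial sign.

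We need only the following properties, which come from the explicit formulas of \cite[\S\S2.3, 3.2, 3.4]{GM}. Put $X_\sigma=\diag(1,0)$, seen in the Lie algebra, and $h_\sigma=\diag(1,-1)$.
\begin{enumerate}
\item[(A1)] Let $\sigma$ be real and split, of weight $k=2m+2$. Let $f_\pm$ be the standard vectors of weights $\pm k$. Then $\langle f_+,f_-\rangle_\sigma\in\Q^\times$ and
\[
\phi_\sigma^\pm:=c_\sigma^\pm(X_\sigma)([h_\sigma])=r\,(i^{-m}f_+\pm i^mf_-),
\]
with $r\in\Q^\times$ independent of the sign. The matrix $\diag(-1,1)$ acts on $\phi_\sigma^\pm$ by $\pm1$.
\item[(A2)] Let $\sigma$ be complex. Then $\phi_\sigma^+:=c_\sigma^+(X_\sigma)([h_\sigma])$ spans the weight zero line of the minimal $\mathrm{SU}(2)$-type.
\item[(A3)] Let $B_\sigma$ be ramified and $E_\sigma\subset B_\sigma$. In this case let $h_\sigma\in E_\sigma\otimes_\R\C$ be an element of trace zero and square one. Then $\phi_\sigma:=[h_\sigma]$ is fixed by $T_\sigma$, and $\langle\phi_\sigma,\phi_\sigma\rangle_\sigma\in\Q^\times$.
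\end{enumerate}

\subsection{The local constants}\label{sec:constants}

Let $v\in S$, and let $\varrho_v=\theta\oplus\theta'$ be a sum of two quadratic characters. Its isomorphism class determines the algebra $E_v$ with $\eta_v=\theta\theta'$, the character $\chi_v=\theta\circ\Nm$, and the algebra $B_v$ of invariant $e_v(\theta)e_v(\theta')$. Fix an embedding $E_v\subset B_v$, diagonal if $E_v$ is split.

We also fix a vector $\phi_v=\phi_v(\varrho_v)$. At an archimedean place it is $\phi_v^{\theta(-1)}$ if $\theta=\theta'$, and the vector of (A3) otherwise. At a finite place, $\chi_v=\chi_v^{-1}$ and multiplicity one show that $I_v$ is the square of a non-zero linear form. So we can choose $\phi_v\in\pi_{v,L}$ with $I_v(\phi_v,\phi_v)\neq0$. For $v\in\cD$ and $\theta=\theta'$ we make the choice given in the proof below. Put
\[
\gamma_v(\varrho_v)=I_v(\phi_v,\phi_v)\,|\ff(\varrho_v)d_F|_v^{-1/2},
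\]
omitting the last factor if $v$ is archimedean.

\begin{lemma}\label{lem:local}
The constants $\gamma_v(\varrho_v)$ are non-zero. For $v\in\cD$ they satisfy
\[
\begin{array}{lll}
\gamma_v(\xi_v\oplus\xi_v)\sim\gamma_v(1\oplus1),&\gamma_v(1\oplus\xi_v)\equiv\gamma_v(1\oplus1)&\text{if $v$ is finite},\\[3pt]
\gamma_v(\xi_v\oplus\xi_v)=-\gamma_v(1\oplus1),\quad&\gamma_v(1\oplus\xi_v)\equiv\ppi^{-1}\gamma_v(1\oplus1)\quad&\text{if $v$ is real}.
\end{array}
\]
\end{lemma}

\begin{proof}
In a Kirillov model we have $\langle\phi,\phi'\rangle_v=b\int\phi(y)\phi'(-y)\,d^\times y$ for some $b\neq0$. Hence
\begin{equation}\label{eq:kirillov}
\int_{F_v^\times}\langle\diag(t,1)\phi,\phi\rangle_v\,\theta(t)\,d^\times t=b\,\theta(-1)\,Z(\phi,\theta)^2,\qquad Z(\phi,\theta)=\int_{F_v^\times}\phi(y)\theta(y)\,d^\times y.
\end{equation}

\emph{Complex places.} The Kirillov function of the vector in (A2) is a non-zero multiple of the positive function $|y|^kK_0(4\ppi|y|)$ (see \cite{Hi}). So \eqref{eq:kirillov} does not vanish.

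\emph{Real places.} The holomorphic and antiholomorphic parts of $\pi_v$ are isotropic. For $t>0$ we have $\langle\diag(t,1)f_\pm,f_\mp\rangle_v=\langle f_+,f_-\rangle_v\bigl(2\sqrt t/(1+t)\bigr)^k$. By (A1), the integral over $T_v$ for $\theta\oplus\theta$ equals
\[
\theta(-1)\cdot4r^2\langle f_+,f_-\rangle_v\cdot2^k\,\Gamma(k/2)^2/\Gamma(k)\in\Q^\times.
\]
By (A3), the integral for $1\oplus\xi_v$ is $2\langle\phi_v,\phi_v\rangle_v\in\Q^\times$. The $L$-factors in $I_v$ are the same in the three cases, except for $L(1,\eta_v)$. This equals $1$ when $E_v$ is split and $\ppi^{-1}$ when $E_v=\C$.

\emph{Finite places in $\cD$.} Here $L(1,\eta_v)$, $L(1,\Pi_v,\ad)$ and the $L(\frac12,\Pi_v\otimes\theta)$ are rational. For $1\oplus\xi_v$ the torus is compact, with volume in $|\ff(\varrho_v)d_F|_v^{1/2}\Q^\times$, and the integrand is locally constant with values in $L$. So $\gamma_v(1\oplus\xi_v)\in L^\times$.

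For $\theta\oplus\theta$, use an additive character $\psi$ of conductor $\cO_v$, give $\cO_v^\times$ volume $1$, and scale the Kirillov model so that $\phi_v^0(1)=1$. Then $\phi_v^0$ is either $1_{\cO_v^\times}$ or $\mu(y)|y|_v1_{\cO_v}(y)$ with $\mu$ unramified and quadratic. In both cases $1_{\cO_v^\times}\in\pi_{v,L}$, so $b\in L^\times$. Let $f$ be the conductor exponent of $\theta$ and $\varpi$ a uniformizer. We take
\[
\phi_v=\begin{pmatrix}1&\varpi^{-f}\\0&1\end{pmatrix}1_{\cO_v^\times},\qquad\text{that is,}\qquad\phi_v(y)=\psi(\varpi^{-f}y)1_{\cO_v^\times}(y).
\]
Then $Z=Z(\phi_v,\theta)$ is a Gauss sum, and $\theta(-1)Z^2=|Z|^2$. This equals $1$ if $f=0$ and $q_v^{-f}\zeta_v(1)^2$ if $f>0$. Since $|\ff(\theta\oplus\theta)|_v^{-1/2}=q_v^f$, we obtain
\[
\gamma_v(\theta\oplus\theta)=\frac{\zeta_v(1)L(1,\Pi_v,\ad)}{\zeta_v(2)L(\frac12,\Pi_v\otimes\theta)^2}\,b\,|Z|^2q_v^f\ \sim\ \frac{\zeta_v(1)L(1,\Pi_v,\ad)}{\zeta_v(2)}\,b.
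\]
The right-hand side lies in $L^\times$ and does not depend on $\theta$.
\end{proof}

\subsection{Unramified places}\label{sec:unram}

Let $v\notin S$. Let $E_v\subset\M_2(F_v)$ be arbitrary, and let $\chi_v$ be a unitary character of $T_v$ of conductor $c\,\cO_{E_v}$, with $c\subseteq\cO_v$. Then $\ff(\varrho_v)=D_{E_v/F_v}c^2$. Choose a maximal order that meets $E_v$ in $\cO_c=\cO_v+c\,\cO_{E_v}$, and let $\phi_v\in\pi_{v,L}$ be the translate of $\phi_v^0$ fixed by its units. By \cite[\S3]{CST},
\begin{equation}\label{eq:unram}
I_v(\phi_v,\phi_v)=|\ff(\varrho_v)d_F|_v^{1/2}\cdot\begin{cases}1&\text{if }c=\cO_v,\\ L(1,\eta_v)^2&\text{otherwise.}\end{cases}
\end{equation}
We can identify the matrix algebra with $\mathrm{End}_{F_v}(E_v)$ so that the order becomes $\mathrm{End}(\cO_c)$. The conjugation of $E_v$ is then a unit $j_v$ of the order. It satisfies
\begin{equation}\label{eq:jv}
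j_v^2=1,\qquad j_ve=\bar ej_v\quad(e\in E_v),\qquad j_v\phi_v=\phi_v.
\end{equation}

\section{Periods and global formulas}\label{sec:global}

\subsection{Periods}\label{sec:periods}

Let $\Ram(B)\subseteq\cD$, and identify the completions of $B$ with the algebras of \S\ref{sec:local}. Let $\kappa=\langle\Psi,\Psi\rangle$ be the Petersson product of the normalized newform of $\Pi$ \cite[\S5.3]{GM}. Embed $\bigotimes_v\pi_v$ in the cusp forms on $G$ by a map $\Phi$ with
\[
\int_{G(F)\backslash G(\A_F)}\Phi(\phi)\Phi(\phi')\,dg=\kappa\prod_v\langle\phi_v,\phi'_v\rangle_v .
\]
This determines $\Phi$ up to sign.

For a sign vector $\varepsilon$, let $c_\varepsilon$ be the product of the local cocycles. Let $\phi^\infty\in\pi^\infty$ be fixed by a compact open subgroup $U$. Then $\ES_\varepsilon(\phi^\infty)$ is the class of the $V$-valued differential form $\beta$ on $G(F)_+\backslash\bigl(G(F_\infty)_+/K_{\infty,+}\times G(\A_F^\infty)/U\bigr)$ given by
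\begin{equation}\label{eq:ES}
(\beta_g(X),\mu)=\Phi\bigl(c_\varepsilon(X)(g_\infty^{-1}\mu)\otimes\phi^\infty\bigr)(g),\qquad\mu\in V.
\end{equation}
Here $K_\infty$ is the standard maximal compact subgroup, and $+$ refers to identity components at infinity.

In lowest and highest degree, $\ES_\varepsilon$ identifies $\pi^\infty$ with the whole Hecke eigenspace of sign $\varepsilon_\R$, which is defined over $L$. The $L$-structure $\pi_L^\infty=\bigotimes_v\pi_{v,L}$ of $\pi^\infty$ is unique up to scalars. So there is a unique $\Omega^\pi_\varepsilon\in\C^\times/L^\times$ such that $\ES_\varepsilon(\phi^\infty)/\Omega^\pi_\varepsilon$ is $L$-rational for all $\phi^\infty\in\pi^\infty_L$. Changing the local identifications amounts to a right translation, which does not affect $\Omega^\pi_\varepsilon$ \cite[\S5.6]{GM}. When $B$ has an Eichler order of discriminant $N$, our normalizations are those of \cite[\S5.3]{GM}, and we recover the periods defined there.

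Poincar\'e duality gives, for $\varepsilon$ of lowest degree,
\begin{equation}\label{eq:duality}
\Omega^\pi_\varepsilon\,\Omega^\pi_{-\varepsilon}\equiv\frac{L(1,\Pi,\ad)}{\ppi^{|\uk|+r_2}(\ppi i)^{r_1+r_1^B}}.
\end{equation}
This is \cite[Proposition 1.4]{GM}, and its proof covers all our algebras. Indeed, it applies the cup product formula \cite[Theorem 5.18]{GM}, valid at every level $U$, to two rational vectors with non-zero pairing. It needs only that their Petersson product lie in $\kappa L^\times$ and that $\vol(U)/\vol(U_0(N))$ be rational.

\subsection{Toric periods}

Let $E=F(\sqrt\alpha)\subset B$ be a quadratic field that is split at the places of $\Sigma_B$. We choose the local identifications so that $E$ is diagonal at those places. For a character $\chi$ of $T(F)\backslash T(\A_F)$, put
\[
P_\chi(\phi)=\int_{T(F)\backslash T(\A_F)}\Phi(\phi)(t)\,\chi(t)\,dt.
\]
With $\varrho=\Ind_E^F\chi$, Waldspurger's formula \cite{Wa85}, in the normalization of \cite[\S2]{CST}, says that for a pure tensor $\phi$
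\begin{equation}\label{eq:wald}
P_\chi(\phi)P_{\chi^{-1}}(\phi)=\frac{\kappa\,\Lambda_F(2)}{2\Lambda(1,\Pi,\ad)}\,\Lambda(\tfrac12,\Pi\times\varrho)\prod_vI_v(\phi_v,\phi_v).
\end{equation}
The next lemma follows the method of \cite{Mo} and \cite[\S5.10]{GM}.

\begin{lemma}\label{lem:toric}
Let $\varepsilon$ be of lowest degree and $\phi^\infty\in\pi_L^\infty$. Put $\phi=\bigotimes_{\sigma\mid\infty}\phi_\sigma\otimes\phi^\infty$, where $\phi_\sigma=\phi_\sigma^{\varepsilon_\sigma}$ for $\sigma\in\Sigma_B$ and $\phi_\sigma$ is as in \textup{(A3)} otherwise. If $\chi^4=1$, there are $x,y\in L$ such that
\[
P_{\chi^{\pm1}}(\phi)=\frac{\Omega^\pi_\varepsilon\,(x\pm iy)}{\sqrt{\alpha^\um\,\|D_{E/F}d_F\|}}.
\]
\end{lemma}

\begin{proof}
Write $T(F_\infty)_+=\R_+^{\Sigma_B}\times K^T$, with $K^T$ compact and connected. The group $K^T$ fixes $\phi$, and $\chi$ is trivial on $T(F_\infty)_+$. Choose a compact open $U^T\subset T(\A_F^\infty)$ that fixes $\phi$, is killed by $\chi$, and makes $\Gamma=T(F)_+\cap U^T$ torsion-free. Then $T(F)\backslash T(\A_F)/K^TU^T$ is a disjoint union of compact tori $Y_t=\Gamma\backslash\R_+^{\Sigma_B}$, indexed by finitely many $t\in T(\A_F^\infty)$.

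The vector $[\sqrt\alpha]\in V_L$ is fixed by $T(F_\infty)$. It equals $\lambda\bigotimes_\sigma[h_\sigma]$ with $\lambda^2=\alpha^\um$. Pull back $\ES_\varepsilon(\phi^\infty)$ to $Y_t$, pair it with $[\sqrt\alpha]$ and integrate. By the definition of the period, the result is $\Omega^\pi_\varepsilon z_t$ with $z_t\in L$. By \eqref{eq:ES}, it is also $\lambda\int_{Y_t}\Phi(\phi)(rt)\,d^\times r$. Therefore
\[
P_{\chi^{\pm1}}(\phi)=\vol(K^TU^T)\,\lambda^{-1}\,\Omega^\pi_\varepsilon\sum_t\chi(t)^{\pm1}z_t .
\]
The lemma follows, since $\vol(K^TU^T)\in\|D_{E/F}d_F\|^{-1/2}\Q^\times$ by \S\ref{sec:measures}.
\end{proof}

\subsection{A formula modulo squares}

\begin{definition}\label{def:adm}
Let $E/F$ be a quadratic field extension, and let $\chi$ be a Hecke character of $E$ trivial on $\A_F^\times$. We call $\varrho=\Ind_E^F\chi$ \emph{admissible} for $(\Pi,S)$ if the following hold.
\begin{enumerate}
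\item[(i)] $\Lambda(\frac12,\Pi\times\varrho)\neq0$.
\item[(ii)] For each $v\in S$ we have $\varrho_v=\theta_v\oplus\theta'_v$ with $\theta_v,\theta_v'$ quadratic. Equivalently, $\chi_v^2=1$.
\item[(iii)] $\chi^2=\omega\circ\Nm_{E/F}$ for a quadratic Hecke character $\omega$ of $F$ such that the number of $v\in S$ with $\omega_v\neq1$ and $e_v(\theta_v)e_v(\theta_v')=-1$ is even.
\end{enumerate}
\end{definition}

For instance, a sum of two distinct quadratic characters is admissible as soon as it satisfies (i), with $\omega=1$.

Let $\varrho$ be admissible. By (i) the global root number is $1$. So by \S\ref{sec:roots} the places $v\in S$ with $e_v(\theta_v)e_v(\theta'_v)=-1$ are even in number, and they form the ramification set of an algebra $B$. The field $E$ is non-split at these places, so it embeds in $B$, and it is split at the places of $\Sigma_B$. Put $\varepsilon_\sigma=\theta_\sigma(-1)$ for $\sigma\in\Sigma_B$, and $\Omega(\varrho)=\Omega^\pi_\varepsilon$. This period depends only on $(\varrho_v)_{v\in S}$.

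\begin{proposition}\label{prop:squares}
There is a constant $\gamma\in\C^\times$ such that, for every admissible $\varrho$,
\[
\Omega(\varrho)^2\sim\gamma\,\cL(\Pi,\varrho)\prod_{v\in S}\gamma_v(\varrho_v).
\]
In particular, $\cL(\Pi,\varrho)\in\C^\times/L^{\times2}$ depends only on $(\varrho_v)_{v\in S}$.
\end{proposition}

\begin{proof}
For $v\in S$, use Skolem--Noether to make the embedding $E_v\subset B_v$ the one fixed in \S\ref{sec:constants}, and take $\phi_v=\phi_v(\varrho_v)$. For $v\notin S$ take $\phi_v$ as in \S\ref{sec:unram}, using the completions of a global maximal order at almost all places. Lemma \ref{lem:toric} applies to $\phi=\bigotimes_v\phi_v$ and provides $x,y\in L$.

We claim that $P_{\chi^{-1}}(\phi)=\pm P_\chi(\phi)$. Choose $j\in B^\times$ with $je=\bar ej$ for all $e\in E$, and put $b=j^2\in F^\times$. Conjugation by $j$ inverts $T$, and $\Phi(\phi)$ is left invariant under $j$. Hence $P_{\chi^{-1}}(\phi)=P_\chi(j\phi)$. By multiplicity one, $P_\chi$ is a product of local functionals $\ell_v$.

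If $v\in S$, then $\chi_v=\chi_v^{-1}$, so $\ell_v\circ j$ is a multiple of $\ell_v$. Since $j$ has order two in $G$, it is $\pm\ell_v$. If $v\notin S$, then \eqref{eq:jv} lets us write $j=a_vj_v$ with $a_v\in E_v^\times$ of norm $b$. Then $\ell_v(j\phi_v)=\chi_v(a_v)^{-1}\ell_v(\phi_v)$ and $\chi_v(a_v)^2=\omega_v(b)$. Almost all the $a_v$ are units. Thus $P_\chi(j\phi)=\zeta P_\chi(\phi)$, where
\[
\zeta^2=\prod_{v\notin S}\omega_v(b)=\prod_{v\in S}\omega_v(b).
\]
For $v\in S$ the character $\omega_v$ is trivial on norms from $E_v$, so it is $1$ or $\eta_v$. Moreover, $\eta_v(b)=-1$ exactly when $B_v$ is ramified. Condition (iii) now gives $\zeta^2=1$, which proves the claim.

It follows that $x=0$ or $y=0$, so $x^2+y^2$ is a square in $L$. It is non-zero by \eqref{eq:wald}, (i), Lemma \ref{lem:local} and \eqref{eq:unram}. Since $\ff(\varrho)$ is $D_{E/F}$ times the square of an ideal,
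\[
P_\chi(\phi)P_{\chi^{-1}}(\phi)\sim\Omega(\varrho)^2\,(\alpha^\um)^{-1}\,\|\ff(\varrho)d_F\|^{-1}.
\]
On the other hand, \eqref{eq:unram} and the definition of $\gamma_v$ give
\[
\prod_vI_v(\phi_v,\phi_v)\sim\|\ff(\varrho)d_F\|^{-1/2}\prod_{v\in S}\gamma_v(\varrho_v).
\]
Substituting both in \eqref{eq:wald} proves the formula, with $\gamma=\kappa\Lambda_F(2)\|d_F\|^{1/2}/\bigl(2\Lambda(1,\Pi,\ad)\bigr)$.
\end{proof}

\subsection{Factorization}\label{sec:factorization}

Let $\cX$ be the set of $n\in\{0,1,2\}^\cD$ with $\sum_vn_v$ even. We write $\delta_v$ for the standard basis vectors. To $n\in\cX$ we attach the algebra ramified where $n_v=1$, and the lowest degree sign vector that is $-1$ exactly at the real places with $n_\sigma=2$. Let $\Omega(n)$ be the corresponding period. Every lowest degree period arises in this way. At a finite place, the values $n_v=0$ and $n_v=2$ give the same period.

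For $v\in\cD$, let $\varrho_v(0)$, $\varrho_v(1)$, $\varrho_v(2)$ be $1\oplus1$, $1\oplus\xi_v$, $\xi_v\oplus\xi_v$. By Lemma \ref{lem:local} there are numbers $g_v(l)$ with $g_v(l)^2\sim\gamma_v(\varrho_v(l))/\gamma_v(1\oplus1)$, such that $g_v(0)=1$ and
\begin{equation}\label{eq:g}
g_v(1)^2\equiv1,\quad g_v(2)=1\quad(v\text{ finite});\qquad\quad g_v(1)^2\equiv\ppi^{-1},\quad g_v(2)=i\quad(v\text{ real}).
\end{equation}
Define $f\colon\cX\to\C^\times/L^\times$ by
\[
f(n)=\frac{\Omega(n)}{\Omega(0)\prod_{v\in\cD}g_v(n_v)}.
\]

Call a quadratic extension $K/F$ \emph{auxiliary} if all places of $S$ split in it and $\Pi_K$ is cuspidal. There are infinitely many. Indeed, by weak approximation we can make $K$ split at $S$ and ramified at a given place outside $S$, and then $\Pi\not\simeq\Pi\otimes\eta_{K/F}$. Fix such a $K$, and let $S_K\supseteq\cD_K$ be the sets of places above $S$ and $\cD$. Note that
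\[
\epsilon(\tfrac12,\Pi_K)=\prod_{v\in S}\epsilon(\tfrac12,\Pi_v)^2=1.
\]

Let $J\subseteq\cD_K$ have even cardinality. We say that a quadratic Hecke character $\theta$ of $K$ has \emph{type $J$} if:
\begin{itemize}
\item $\theta_w=\xi_v$ for each $w\in J$, where $w\mid v$, and $\theta_w=1$ for $w\in S_K\setminus J$;
\item $\theta$ is not $\Gal(K/F)$-invariant, and $\Lambda(\frac12,\Pi_K\otimes\theta)\neq0$.
\end{itemize}
By Proposition \ref{prop:twists}, applied to $\Pi_K$, there are infinitely many characters of each type. Define $n(J)\in\cX$ by $n(J)_v=\#\{w\in J: w\mid v\}$.

\begin{lemma}\label{lem:f}
If $\theta$ has type $J$ and $\theta_0$ has type $\emptyset$, then $f(n(J))^2\sim\cL(\Pi_K,\theta)/\cL(\Pi_K,\theta_0)$.
\end{lemma}

\begin{proof}
The local component of $\Ind_K^F\theta$ is $\varrho_v(n(J)_v)$ at $v\in\cD$, and $1\oplus1$ at the other places of $S$. By Lemma \ref{lem:dihedral} this representation is admissible: we can take $\omega=\eta_{K/F}$, which is trivial at every place of $S$. Its period is $\Omega(n(J))$. Apply Proposition \ref{prop:squares} and Lemma \ref{lem:dihedral} to $\theta$ and to $\theta_0$, and divide.
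\end{proof}

\begin{proposition}\label{prop:exchange}
If $n^1,\dots,n^4\in\cX$ satisfy $n^1+n^2=n^3+n^4$, then $f(n^1)f(n^2)\equiv f(n^3)f(n^4)$.
\end{proposition}

\begin{proof}
For $v\in\cD$, let $v',v''$ be the places of $K$ above it, and consider the list $v',v'',v',v''$. Put its first $n^1_v$ entries in a set $J_1$, and the next $n^2_v$ entries in a set $J_2$. Build $J_3,J_4$ from $n^3,n^4$ in the same way. Then $n(J_l)=n^l$ for each $l$, and the indicator functions satisfy $1_{J_1}+1_{J_2}=1_{J_3}+1_{J_4}$.

Choose distinct characters $\theta_1,\dots,\theta_4$ of types $J_1,\dots,J_4$. The representations $\theta_1\oplus\theta_2$ and $\theta_3\oplus\theta_4$ are admissible for $(\Pi_K,S_K)$, and they are isomorphic at every place of $S_K$. Proposition \ref{prop:squares}, applied over $K$, gives
\[
\cL(\Pi_K,\theta_1)\cL(\Pi_K,\theta_2)\sim\cL(\Pi_K,\theta_3)\cL(\Pi_K,\theta_4).
\]
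We conclude by Lemma \ref{lem:f} and \eqref{eq:square}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $L=L_\Pi$. We first find $s_v\in\C^\times$ such that $f(n)\equiv\prod_vs_v^{n_v}$ for all $n\in\cX$. We may assume that $\cD$ contains some place $v_0$. Choose $s$ with $s^2\equiv f(2\delta_{v_0})$, and put $s_v=f(\delta_v+\delta_{v_0})/s$. For $v,w\in\cD$, possibly equal, apply Proposition \ref{prop:exchange} to
\[
(\delta_v+\delta_w)+2\delta_{v_0}=(\delta_v+\delta_{v_0})+(\delta_w+\delta_{v_0}).
\]
This gives $f(\delta_v+\delta_w)\equiv s_vs_w$. Every non-zero $n\in\cX$ satisfies $n+0=n'+(\delta_v+\delta_w)$ for some $n'\in\cX$ and some $v,w$. Since $f(0)=1$, the product formula follows by induction.

Now put
\[
\Omega_0=\Omega(0),\qquad t_\sigma=(is_\sigma^2)^{-1},\qquad u_v=s_vg_v(1).
\]
For finite $v$ we have $\Omega(2\delta_v)=\Omega(0)$, so $s_v^2\equiv1$. By \eqref{eq:g}, the product formula for $f$ is then the first congruence of \eqref{eq:main}. We also get $u_v^2\equiv1$ for $v$ finite, and $u_\sigma^2\equiv s_\sigma^2/\ppi=(\ppi i\,t_\sigma)^{-1}$ for $\sigma$ real.

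It follows that
\[
\Omega^\pi_{(\varepsilon_\R,\underline1)}\,\Omega^\pi_{(-\varepsilon_\R,\underline1)}\equiv\Omega_0^2\prod_{\sigma\in\Sigma_B^\R}t_\sigma^{-1}\prod_{v\in\Ram(B)}u_v^2\equiv\Omega_0^2\,(\ppi i)^{-r_1^B}\prod_{\sigma\ \mathrm{real}}t_\sigma^{-1}.
\]
Divide this by \eqref{eq:duality} for $\varepsilon=(-\varepsilon_\R,\underline1)$. The powers $(\ppi i)^{-r_1^B}$ cancel, and we obtain the second congruence of \eqref{eq:main}, with $R$ given by \eqref{eq:R}.
\end{proof}

Since $t_\sigma\equiv\Omega(0)/\Omega(2\delta_\sigma)$, we have $f(2\delta_\sigma)\equiv(it_\sigma)^{-1}$. So Lemma \ref{lem:f} computes $t_\sigma$, for any choice of $L$ and $S$.

\begin{corollary}\label{cor:t}
Let $K$ be auxiliary, and let $J_\sigma$ consist of its two places above a real place $\sigma$. If $\theta$ has type $J_\sigma$ and $\theta_0$ has type $\emptyset$, then
\[
-t_\sigma^{-2}\sim\cL(\Pi_K,\theta)/\cL(\Pi_K,\theta_0).
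\]
\end{corollary}

\subsection{Base change}\label{sec:basechange}

\begin{proof}[Proof of Theorem \ref{thm:bc}]
Take $L=L_\Pi$. Choose an auxiliary $K\neq F'$, and put $K'=KF'$. The representations $\Pi_{F'}$ and $\Pi_{K'}$ are cuspidal, since they are discrete series at a real place. So $K'/F'$ is auxiliary for $\Pi_{F'}$ and the set of places above $S$.

Choose characters $\theta,\theta_0$ of $K$ of types $J_\sigma,\emptyset$, and characters $\theta',\theta_0'$ of $K'$ of types $J_{\sigma'},\emptyset$. By Proposition \ref{prop:twists} we may assume that $\theta'$ and $\theta_0'$ are not $\Gal(K'/K)$-invariant. The same proposition gives a quadratic character $\mu\neq\theta,\theta_0$ of $K$ with $\Lambda(\frac12,\Pi_K\otimes\mu)\neq0$ and $\mu_w=\eta_{F'/F,v}$ whenever $w\mid v\in S$. Its sign condition holds because each $e_v(\eta_{F'/F,v})$ occurs twice.

We compare $\Ind_{K'}^K\theta'$ with $\theta\oplus\mu$ at a place $w\mid v\in S$. If $v\neq\sigma$, both are $1\oplus\eta_{F'/F,v}$. If $v=\sigma$, then $w$ splits in $K'$, and exactly one of the two places above it lies over $\sigma'$. So both are $\mathrm{sgn}\oplus1$.

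The representation $\theta\oplus\mu$ is admissible for $(\Pi_K,S_K)$. So is $\Ind_{K'}^K\theta'$, by Lemma \ref{lem:dihedral}, with $\omega=\eta_{K'/K}$. Here the parity condition in (iii) holds because the two places of $K$ above each $v\in S$ carry the same local data. The same arguments apply to $\Ind_{K'}^K\theta'_0$ and $\theta_0\oplus\mu$. Proposition \ref{prop:squares} over $K$ therefore gives
\[
\cL(\Pi_K,\Ind_{K'}^K\theta')\sim\cL(\Pi_K,\theta)\cL(\Pi_K,\mu),\qquad
\cL(\Pi_K,\Ind_{K'}^K\theta'_0)\sim\cL(\Pi_K,\theta_0)\cL(\Pi_K,\mu).
\]
Dividing and using Lemma \ref{lem:dihedral}, we obtain
\[
\cL(\Pi_{K'},\theta')/\cL(\Pi_{K'},\theta_0')\sim\cL(\Pi_K,\theta)/\cL(\Pi_K,\theta_0).
\]
By Corollary \ref{cor:t} this says $t_{\sigma'}(\Pi_{F'})^2\sim t_\sigma(\Pi)^2$, and \eqref{eq:square} finishes the proof.
\end{proof}

\appendix

\section{The Birch and Swinnerton-Dyer formula modulo squares}\label{app:bsd}

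Let $\Pi$ be attached to $A/F$, and take $L=\Q$. Write $A\colon y^2=x^3+a_4x+a_6$ with $\omega_A=dx/y$, and let $\Delta_A$ be the discriminant of the cubic. Take $S$ large enough to contain the places above $6$, and those where this equation is not integral or has bad reduction. Let $K$ be auxiliary. For $a\in K^\times$, let $A^a/K$ be the twist $y^2=x^3+a^2a_4x+a^3a_6$. Its differential $\omega^a=dx/y$ corresponds to $\omega_A/\sqrt a$.

\begin{proposition}\label{prop:bsd}
Let $\theta_b$ have type $\emptyset$. Then $\Omega_0^2\equiv\ppi^{-2d}\,\Omega_A^2\,\Sha(A^b)$. If $\sigma$ is a real place and $\theta_a$ has type $J_\sigma$, then
\[
(\tau_\sigma/t_\sigma)^2\sim\Sha(A^a)/\Sha(A^b).
\]
\end{proposition}

\begin{proof}
Write $C_w=C_w(A_K,\omega_A)$ and $C_w^a=C_w(A^a,\omega^a)$. If $w\in S_K\setminus J_\sigma$, then $a$ is a square in $K_w$, so $C_w^a=|a|_w^{-1/2}C_w$. If $w\in J_\sigma$, then $a$ is negative at $w$, so $C^a_w=|a|_w^{-1/2}r|\tau_\sigma|^{-1}C_w$. Here $r\in\Q^\times$ is the same at both places.

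Let $w\notin S_K$, so that $C_w=1$. Write $a=a_0z^2$ with $a_0$ of valuation $0$ or $1$. The equation of $A^{a_0}$ is minimal, and hence
\[
C_w^a=c_w(A^a)\,|a|_w^{-1/2}\,|\ff(\theta_a)|_w^{1/2}.
\]
If $a_0$ is a unit, then $c_w(A^a)=1$. Otherwise the reduction has type $\mathrm I_0^*$, and $c_w(A^a)\in\{1,2,4\}$ is one plus the number of roots of the cubic modulo $w$. In both cases, $c_w(A^a)$ fails to be a square exactly when the Hilbert symbol $(\Delta_A,a)_w$ is $-1$.

The product of these symbols over $S_K$ is $1$, since only the two places of $J_\sigma$ contribute and they contribute equally. By reciprocity, $\prod_{w\notin S_K}c_w(A^a)$ is a square. The product formula and the identity $|\tau_\sigma|^2=-\tau_\sigma^2$ now give the first of the following relations, and the same argument gives the second:
\begin{equation}\label{eq:C}
\|\ff(\theta_a)\|^{1/2}\prod_wC_w^a\sim-\tau_\sigma^{-2}\prod_wC_w,\qquad\qquad\|\ff(\theta_b)\|^{1/2}\prod_wC_w^b\sim\prod_wC_w.
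\end{equation}
The two twists have the same archimedean $L$-factors. Therefore
\[
\cL(\Pi_K,\theta_a)/\cL(\Pi_K,\theta_b)\sim-\tau_\sigma^{-2}\,\Sha(A^a)/\Sha(A^b),
\]
and the second claim follows from Corollary \ref{cor:t}.

For the first claim, write $\varrho=\Ind_K^F\theta_b=\Ind_E^F\chi$. At all places of $S$ the field $E$ is split and $\chi$ is trivial. So the explicit Waldspurger formula \cite[Theorem 5.15]{GM} applies with $B=\M_2(F)$. For a suitable translate $\phi^\infty$ of the newvector, it gives
\[
P_\chi(\phi)P_{\chi^{-1}}(\phi)\equiv\ppi^{-2d}\,\|\ff(\varrho)\|^{1/2}\,L(1,A^b).
\]
By Lemma \ref{lem:toric}, the left-hand side is $\equiv\Omega_0^2$. We also have $\|\ff(\varrho)\|^{1/2}\equiv|\mathrm{disc}\,K|^{1/2}\|\ff(\theta_b)\|^{1/2}$, and $\prod_wC_w\equiv\Omega_A^2$ because the archimedean places split in $K$. The claim now follows from \eqref{eq:C}.
\end{proof}

\section{Non-vanishing of quadratic twists}\label{app:twists}

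We use the following theorem of Waldspurger \cite[Th\'eor\`eme 4]{Wa91}; see also \cite{FH}. Let $\Pi$ be a cuspidal representation of $\PGL_2$ over a number field, with $\epsilon(\frac12,\Pi)=1$. Then for any finite set of places there is a quadratic Hecke character $\theta$, trivial at those places, with $\Lambda(\frac12,\Pi\otimes\theta)\neq0$.

\begin{proposition}\label{prop:twists}
Let $(\lambda_v)_{v\in S}$ be local quadratic characters with $\epsilon(\frac12,\Pi)\prod_{v\in S}e_v(\lambda_v)=1$. There are infinitely many quadratic Hecke characters $\theta$ such that $\theta_v=\lambda_v$ for all $v\in S$, $\Lambda(\frac12,\Pi\otimes\theta)\neq0$, and no non-trivial automorphism of $F$ fixes $\theta$.
\end{proposition}

\begin{proof}
Let $p$ be a prime that splits completely in $F$ and lies below no place of $S$. By weak approximation there is a quadratic character $\theta^0$ with components $\lambda_v$ on $S$ that ramifies at exactly one place above $p$. Since $e_v=1$ outside $S$ and $\prod_v\theta^0_v(-1)=1$,
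\[
\epsilon(\tfrac12,\Pi\otimes\theta^0)=\epsilon(\tfrac12,\Pi)\prod_{v\in S}e_v(\lambda_v)=1.
\]
Apply Waldspurger's theorem to $\Pi\otimes\theta^0$. We get a character $\theta$ that agrees with $\theta^0$ on $S$ and above $p$, and has non-zero central value. The automorphism group of $F$ permutes the places above $p$ freely, so only the identity fixes $\theta$. As $p$ varies we obtain infinitely many characters.
\end{proof}

\begin{thebibliography}{Wa91}

\bibitem[Car]{Car} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem[Cas]{Cas} J. W. S. Cassels, \emph{Arithmetic on curves of genus 1, IV}, J. reine angew. Math. 211 (1962).

\bibitem[Cl]{Cl} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

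\bibitem[CST]{CST} L. Cai, J. Shu and Y. Tian, \emph{Explicit Gross--Zagier and Waldspurger formulae}, Algebra Number Theory 8 (2014).

\bibitem[DD]{DD} T. Dokchitser and V. Dokchitser, \emph{On the Birch--Swinnerton-Dyer quotients modulo squares}, Ann. of Math. 172 (2010).

\bibitem[Fa]{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem[FH]{FH} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. 142 (1995).

\bibitem[GM]{GM} X. Guitart and S. Molina, \emph{Periods of modular forms and applications to the conjectures of Oda and of Prasanna--Venkatesh}, arXiv:2507.05021.

\bibitem[GMS]{GMS} X. Guitart, M. Masdeu and M. H. \c{S}eng\"un, \emph{Darmon points on elliptic curves over number fields of arbitrary signature}, Proc. London Math. Soc. 111 (2015).

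\bibitem[Ha]{Ha} M. Harris, \emph{$L$-functions of $2\times2$ unitary groups and factorization of periods of Hilbert modular forms}, J. Amer. Math. Soc. 6 (1993).

\bibitem[Hi]{Hi} H. Hida, \emph{On the critical values of $L$-functions of $\mathrm{GL}(2)$ and $\mathrm{GL}(2)\times\mathrm{GL}(2)$}, Duke Math. J. 74 (1994).

\bibitem[IP]{IP} A. Ichino and K. Prasanna, \emph{Hodge classes and the Jacquet--Langlands correspondence}, Forum Math. Pi 11 (2023).

\bibitem[Li]{Li} J. Lin, \emph{Factorization of global arithmetic automorphic periods on unitary groups}, arXiv:2612.44046; earlier version arXiv:1705.01400.

\bibitem[LX]{LX} Q. Lv and B. Xie, \emph{Comparison of canonical periods under base change}, arXiv:2512.08599.

\bibitem[Mo]{Mo} S. Molina, \emph{Waldspurger formulas in higher cohomology}, preprint.

\bibitem[MS]{MS} J. S. Milne and K.-y. Shih, \emph{The action of complex conjugation on a Shimura variety}, Ann. of Math. 113 (1981).

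\bibitem[Od]{Od} T. Oda, \emph{Hodge structures of Shimura varieties attached to the unit groups of quaternion algebras}, Adv. Stud. Pure Math. 2 (1983).

\bibitem[PV]{PV} K. Prasanna and A. Venkatesh, \emph{Automorphic cohomology, motivic cohomology, and the adjoint $L$-function}, Ast\'erisque 428 (2021).

\bibitem[Sa]{Sa} H. Saito, \emph{On Tunnell's formula for characters of $\mathrm{GL}(2)$}, Compositio Math. 85 (1993).

\bibitem[Sh83]{Sh83} G. Shimura, \emph{Algebraic relations between critical values of zeta functions and inner products}, Amer. J. Math. 105 (1983).

\bibitem[Sh88]{Sh88} G. Shimura, \emph{On the critical values of certain Dirichlet series and the periods of automorphic forms}, Invent. Math. 94 (1988).

\bibitem[TU]{TU} J. Tilouine and E. Urban, \emph{Integral period relations and congruences}, arXiv:1811.11166.

\bibitem[Tu]{Tu} J. Tunnell, \emph{Local $\epsilon$-factors and characters of $\mathrm{GL}(2)$}, Amer. J. Math. 105 (1983).

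\bibitem[Wa85]{Wa85} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. 54 (1985).

\bibitem[Wa91]{Wa91} J.-L. Waldspurger, \emph{Correspondances de Shimura et quaternions}, Forum Math. 3 (1991).

\bibitem[Yo94]{Yo94} H. Yoshida, \emph{On the zeta functions of Shimura varieties and periods of Hilbert modular forms}, Duke Math. J. 75 (1994).

\bibitem[Yo95]{Yo95} H. Yoshida, \emph{On a conjecture of Shimura concerning periods of Hilbert modular forms}, Amer. J. Math. 117 (1995).

\end{thebibliography}

\end{document}
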